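\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\tQ}{{\widetilde Q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\length}{length}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exml}[thm]{Example}
\theoremstyle{remark}
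\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Double points and the resolution property]
{Ordinary double points, \'etale group schemes and the resolution property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $\Q$-factorial scheme with affine diagonal has the resolution property.
We prove a converse for log terminal singularities which are
three-dimensional or are complete intersections: if such a singularity is
not $\Q$-factorial, then nine copies of it can be glued into a scheme with
affine diagonal and without the resolution property. For the ordinary
double point, the Brauer map of the resulting scheme is not surjective.
The same method gives a nontrivial affine \'etale group scheme, over a
normal affine threefold, all of whose representations are trivial.
\end{abstract}

\maketitle

\section{Introduction} \label{s.intro}

Several basic questions about a scheme or a stack ask whether it carries
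enough vector bundles. A stack is a quotient stack when it has a vector
bundle on which the stabilizers act faithfully. A class in $H^2(X,\G_m)$
comes from an Azumaya algebra when there is a twisted vector bundle of
positive rank. The \emph{resolution property} demands that every coherent
sheaf be a quotient of a vector bundle.

Edidin, Hassett, Kresch and Vistoli \cite{EHKV} related these conditions
and showed that the first two can fail, for a Deligne--Mumford stack and
for a torsion class respectively. Their examples are glued along the
complement of a subset of codimension two, across which transition
matrices extend by normality. Such a gluing never has affine diagonal.
Totaro \cite[Question~1]{To} asked whether this is the only obstruction:
does every Noetherian stack with quasi-finite stabilizers and affine
diagonal have the resolution property? For schemes, the answer is known to
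be yes under a local hypothesis, that of being $\Q$-factorial \cite{BS}.

One would like to know whether that hypothesis is needed, or whether it
appears only because the proof uses line bundles. We show that it is
needed, already for the simplest singularity which it excludes. Our
results are the following.
(i) There is a threefold with affine diagonal, with nine ordinary double
points and no other singularities, which does not have the resolution
property (Theorem~\ref{t.node}) and whose Brauer map is not surjective
(Theorem~\ref{t.brauer}).
(ii) Among log terminal threefolds, and among log terminal local complete
intersections of any dimension, the $\Q$-factorial ones are exactly the
local models for which Totaro's question for schemes has a positive answer
(Theorem~\ref{t.klt}).
(iii) There is a nontrivial affine \'etale group scheme $G$ over a normal
affine toric threefold which has only trivial representations, even
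\'etale locally at the singular point (Theorem~\ref{t.group}). Thus $BG$ is
a Deligne--Mumford stack with affine diagonal, \'etale over an affine
variety, which is not a quotient stack.

These stand in contrast with the positive results for separated surfaces
of Schr\"oer and Vezzosi \cite{SV}, Gross \cite{Gr} and Mathur \cite{Ma},
and with the theorem of Mathur and Schr\"oer \cite{MS} on the resolution
property away from codimension three. The stacks known not to be quotient
stacks are surveyed in \cite[\S2.1]{AHL}; none of those listed there is a
Deligne--Mumford stack with affine diagonal. We should say plainly what we
do not prove. Our examples are singular and nonseparated, so they decide
neither the separated case \cite[Question~2.1]{AHL} nor the smooth case of
these problems.

All three results come from one extension theorem for transition matrices
(Theorem~\ref{t.hartogs}). The overlaps in our examples are affine, so no
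single matrix is forced to extend. It is the cocycle condition which
forces extension, through two opposite inequalities for second Chern
characters and an average over all pairs of charts. Second Chern classes
were used to constrain vector bundles on singular threefolds by Payne
\cite{Pa}, in the toric equivariant setting. The strategy of testing a
module over a three-dimensional cone against Chern classes on the
exceptional surface underlies the recent counterexamples to the small
Cohen--Macaulay conjecture \cite{An,Ch,OAI}. We use no result from these
papers.

In Section~\ref{s.schemes} we recall the resolution property, construct
the basic example, and state the results on schemes.
Section~\ref{s.gerbes} does the same for Brauer classes and group schemes.
The proofs are collected in Section~\ref{s.proofs}.

\section{Schemes and the resolution property} \label{s.schemes}

\subsection{The resolution property}
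We work over an algebraically closed field $k$, of any characteristic
unless we say otherwise. Schemes and stacks are of finite type over $k$,
varieties are integral and separated, and vector bundles have finite rank.

A scheme has affine diagonal if and only if it is covered by affine open
subsets whose pairwise intersections are affine. A scheme with the
resolution property has affine diagonal \cite[Proposition~1.3]{To}, and
the resolution property passes to locally closed subschemes. A normal
scheme is \emph{$\Q$-factorial} if every Weil divisor has a nonzero
multiple which is Cartier. We say that it is $\Q$-factorial \emph{in
codimension three} if this holds at all points of codimension at most
three. By \cite[1.3]{BS}, a $\Q$-factorial scheme with affine diagonal has
an ample family of line bundles. It therefore has the resolution property,
by the theorem of Kleiman and Illusie; see \cite[\S2]{To}.

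\subsection{Results on schemes} \label{s.results}
Let $Q$ be the threefold ordinary double point, viewed as the variety of
matrices
$$\begin{pmatrix} x_{12}&x_{14}\\ x_{32}&x_{34}\end{pmatrix}$$
of rank at most one. The rows are numbered $1,3$ and the columns $2,4$.
Let $P_i\subset Q$ be the plane on which row or column $i$ vanishes. For
$i$ odd and $j$ even, $P_i\cup P_j$ is the zero locus of $x_{ij}$.

Let $A=\F_3^2$, and let $\chi_1,\dots,\chi_4\colon A\to\F_3$ be the linear
forms sending $(u,v)$ to $u$, $v$, $u+v$, $u-v$. Any two of them are
coordinates on $A$. For $a\in A$ put
$$U_a=Q\smallsetminus\bigcup_{\chi_i(a)\ne0}P_i.$$
Then $U_0=Q$, $U_{-a}=U_a$, and $U_a\cap U_b\subset U_{a+b}$. If $a\neq0$,
exactly three of the planes are removed. Their union is the zero locus of
a product of two of the $x_{ij}$. Hence every $U_a$ is affine.

\begin{exml} \label{e.X}
Take a copy $Q_a$ of $Q$ for each $a\in A$, and glue $Q_a$ to $Q_b$ by the
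identity map of $U_{a-b}$. The result is an integral scheme $X$ with affine
diagonal, and with a morphism $X\to Q$ which is a local isomorphism. Its
singular points are the vertices of the nine cones $Q_a$.
\end{exml}

\begin{thm} \label{t.node}
A homomorphism between vector bundles on $X$ has the same rank at all nine
singular points. In particular, the ideal sheaf of a singular point is not
a quotient of a vector bundle, and $X$ does not have the resolution
property.
\end{thm}

The ordinary double point turns out to be typical. In characteristic zero,
we call a normal variety $Z$ \emph{log terminal} if $(Z,\Delta)$ is
Kawamata log terminal for some effective $\Q$-divisor $\Delta$.

\begin{thm} \label{t.klt}
Let $Z$ be a log terminal variety over a field $k$ of characteristic zero.
Consider the following conditions.
\begin{itemize}
\item[(i)] $Z$ is $\Q$-factorial.
\item[(ii)] Every scheme with affine diagonal which is covered by open
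subschemes isomorphic to open subschemes of $Z$ has the resolution
property.
\item[(iii)] $Z$ is $\Q$-factorial in codimension three.
\end{itemize}
Then {\em (i)} $\Rightarrow$ {\em (ii)} $\Rightarrow$ {\em (iii)}. If $Z$
has dimension three, or is a local complete intersection, the three
conditions are equivalent.
\end{thm}

We now state the extension theorem behind these results. Let $\tQ\to Q$ be
the blow-up of the vertex. It is the total space of $\cO(-1,-1)$ over
$\bP^1\times\bP^1$, and the exceptional divisor is the zero section. The
strict transforms of $P_1$ and $P_3$ are fibers of the first projection
$\tQ\to\bP^1$, and those of $P_2$ and $P_4$ are fibers of the second.

\begin{defn} \label{d.test}
Let $Y$ be a smooth quasi-projective threefold with a dominant morphism to
$\tQ$. Write $E=D_0$ for the pullback of the exceptional divisor, and
$D_1,\dots,D_4$ for the pullbacks of the strict transforms of
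$P_1,\dots,P_4$. We call $Y$ a \emph{test threefold} if
\begin{itemize}
\item[(a)] the irreducible components of $E$ are smooth and projective;
\item[(b)] no two of $D_0,\dots,D_4$ have a component in common, and no
three have a curve in common.
\end{itemize}
A component of $E$ is \emph{essential} if it maps onto $\bP^1\times\bP^1$.
\end{defn}

The first example is $\tQ$ itself. An open neighborhood of $E$ in a test
threefold is again a test threefold.

\begin{thm} \label{t.hartogs}
Let $Y$ be a test threefold with function field $K$. Let
$h_a\in\GL_N(K)$, for $a\in A$, be matrices such that $h_a^{-1}h_b$ is
regular on the inverse image of $U_{a-b}$ for all $a,b\in A$. Then
$h_a^{-1}h_b\in\GL_N(\cO_{Y,F})$ for all $a,b$ and every essential
component $F$ of $E$.
\end{thm}

\begin{remark}
The statement concerns the whole family of matrices. For instance, if
$\chi_1(a)$ and $\chi_2(a)$ are nonzero, then $1/x_{12}$ is a unit on $U_a$
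with a pole along $E$.
\end{remark}

\section{Gerbes and group schemes} \label{s.gerbes}

\subsection{Brauer groups}
Let $\Br(X)$ be the group of classes of Azumaya algebras on $X$, and
$\Br'(X)$ the torsion subgroup of $H^2(X,\G_m)$. A class $\alpha$ lies in
the image of the Brauer map $\Br(X)\to\Br'(X)$ if and only if there is an
$\alpha$-twisted vector bundle of positive rank; see \cite[\S2]{dJ}.

Let $X$ be as in Example~\ref{e.X}. Let $\cL$ be the pullback of
$\cO(1,0)$ to $Q\smallsetminus\{0\}$. Given a function $n\colon A\to\Z$, we
glue the trivial $\G_m$-gerbes on the charts $Q_a$ by means of the line
bundles $\cL^{n(a)-n(b)}$ on the overlaps. This defines a class
$\alpha_n\in H^2(X,\G_m)$, additive in $n$. An $\alpha_n$-twisted vector
bundle consists of vector bundles $\cV_a$ on $Q$ and isomorphisms
\begin{equation} \label{eq.twisted}
\cV_a\otimes\cL^{n(a)}\simeq\cV_b\otimes\cL^{n(b)}
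\quad\text{on }U_{a-b}\qquad(a\ne b)
\end{equation}
satisfying the cocycle condition.

\begin{thm} \label{t.brauer}
Let $\delta\colon A\to\Z$ be the characteristic function of $0$. The class
$\alpha_\delta$ has order $3$ and does not lie in the image of the Brauer
map.
\end{thm}

The class $\alpha_\delta$ lifts to $H^2(X,\mu_3)$. By
\cite[Theorem~3.6]{EHKV}, a $\mu_3$-gerbe is a quotient stack if and only
if its class in $H^2(X,\G_m)$ lies in the image of the Brauer map. This
gives the following.

\begin{cor} \label{c.gerbe}
Suppose the characteristic is not $3$. There is a three-dimensional
Deligne--Mumford stack with affine diagonal and finite stabilizer, whose
only singularities are ordinary double points, and which is not a quotient
stack.
\end{cor}

\subsection{\'Etale group schemes}
A \emph{representation} of a group scheme $G$ over $S$ is a homomorphism
$G\to\GL(\cV)$, where $\cV$ is a vector bundle on $S$. Over a field or a
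Dedekind domain, every flat affine group scheme of finite type has a
faithful representation. A reductive group scheme has one exactly when its
radical is isotrivial \cite{Gi}, and so always has one \'etale locally.

For the rest of this section the characteristic is neither $2$ nor $3$.

\begin{exml} \label{e.G}
The union $H=\coprod_{a\in A}U_a$ is an open subgroup scheme of the
constant group scheme $A\times Q$ over $Q$. Let $S=Q/\{\pm1\}$. This is the
cone over $\bP^1\times\bP^1$ in its anticanonical embedding, a normal
affine toric threefold. The involution $(a,q)\mapsto(-a,-q)$ of $H$
respects the group law and covers an involution of $Q$ which is free away
from the vertex. So $H$ descends to an \'etale commutative group scheme
over $S\smallsetminus\{0\}$. Let $G$ be its extension by zero to $S$.

As a scheme, $G$ is the disjoint union of the identity section $S$ and of
four affine schemes $U_a$, one for each pair $\pm a\ne0$. Thus $G$ is
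affine and \'etale over $S$. Its generic fiber has order $9$, and its fiber
over the vertex is trivial.
\end{exml}

\begin{thm} \label{t.group}
Let $T\to S$ be an \'etale morphism from a variety, whose image contains
the vertex. Every representation of $G\times_ST$ is trivial.
\end{thm}

A quotient stack has a vector bundle on which all stabilizers act
faithfully \cite[Lemma~2.12]{EHKV}, and a Deligne--Mumford stack with the
resolution property is a quotient stack \cite[Theorems~2.7
and~2.14]{EHKV}. Hence:

\begin{cor} \label{c.BG}
The stack $BG$ is a normal Deligne--Mumford stack with affine diagonal,
\'etale over the affine variety $S$. It is not a quotient stack and does
not have the resolution property, and this remains so over every \'etale
neighborhood of the vertex of $S$.
\end{cor}

\begin{remark}
It is asked in \cite{BR} whether $BG$ has the resolution property when $G$
is an affine \'etale group scheme over a \emph{regular} ring of dimension
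three. Corollary~\ref{c.BG} shows that the answer is no if regular is
weakened to normal. We do not know the answer over a regular ring.
\end{remark}

\section{Proofs of results} \label{s.proofs}

\subsection{Two inequalities}
Fix a test threefold $Y$ with function field $K$, and write
$E=\sum e_FF$, where $F$ runs over the components of $E$. Since these are
projective, we may define, for a coherent sheaf $\cA$ on $Y$, the rational
number
$$c(\cA)=\ch_2(\cA)\cdot E=\sum_Fe_F\int_F\ch_2(\cA)|_F.$$
It is additive in exact sequences. If the support of $\cA$ has dimension at
most one, then
\begin{equation} \label{eq.curves}
c(\cA)=\sum_\Gamma\length_\Gamma(\cA)\,(\Gamma\cdot E),
\end{equation}
where $\Gamma$ runs over the integral curves in $Y$ and the length is taken
at the generic point of $\Gamma$.

We shall describe reflexive sheaves by their lattices. Suppose that for
each prime divisor $P$ of $Y$ we are given an $\cO_{Y,P}$-lattice in $K^N$,
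equal to $\cO_{Y,P}^N$ for all but finitely many $P$. There is then a
unique reflexive coherent subsheaf $\cM\subset K^N$ whose stalk $\cM_P$ is
the given lattice for each $P$.

\begin{lemma} \label{l.positive}
Let $\cM\subset K^N$ be a reflexive sheaf which equals $\cO_Y^N$ outside
$E$. Then $c(\cM)\ge0$. If $c(\cM)=0$, then $\cM_F=\cO_{Y,F}^N$ for every
essential component $F$.
\end{lemma}

\begin{proof}
Intersect $\cM$ with the coordinate flag $K\subset K^2\subset\dots\subset
K^N$. The successive quotients are coherent subsheaves of $K$ which equal
$\cO_Y$ outside $E$. They have the form $\cI_n\otimes\cO_Y(W_n)$, where
$W_n$ is a divisor supported on $E$, and $\cI_n$ is the ideal of a
subscheme of dimension at most one supported on $E$. If $\Gamma_n$ is the
$1$-cycle of that subscheme, then
$$c(\cM)=\sum_{n=1}^N\left(\tfrac12W_n^2\cdot E-\Gamma_n\cdot E\right).$$

The divisor class $L=-E$ is the pullback of $\cO(1,1)$. So it has
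nonnegative degree on every curve in $E$, and $-\Gamma_n\cdot E\ge0$.
Moreover $L^2\cdot F\ge0$ for every component $F$, with strict inequality
when $F$ is essential. Write a divisor supported on $E$ as
$W=\sum w_Fe_FF$, with $w_F\in\Q$. Expanding, we find
$$W^2\cdot E=\sum_Fw_F^2\,e_F\,(L^2\cdot F)
+\sum_{\{F,F'\}}(w_F-w_{F'})^2\,e_Fe_{F'}\,(F\cdot F'\cdot L),$$
the second sum being over unordered pairs of distinct components. Every
term is nonnegative. Hence $c(\cM)\ge0$.

Suppose $c(\cM)=0$, and let $F$ be essential. Then $F$ has coefficient zero
in each $W_n$. For $n=1$, this shows that the first basis vector of $K^N$
lies in $\cM_F$. The argument applies to any ordering of the coordinates,
so $\cO_{Y,F}^N\subset\cM_F$. The length of the quotient is the coefficient
of $F$ in $\sum W_n$, which is zero.
\end{proof}

\begin{lemma} \label{l.negative}
Let $1\le i\le4$, and let $\cM\subset K^N$ be a reflexive sheaf which
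equals $\cO_Y^N$ outside $D_i$. Then $c(\cM)\le0$.
\end{lemma}

\begin{proof}
Let $F$ be a component of $E$. It is a Cartier divisor and $\cM$ is
torsion-free, so $\ch_2(\cM)|_F=\ch_2(\cM|_F)$. Since $\cM$ satisfies
Serre's condition $S_2$, the sheaf $\cM|_F$ is torsion-free on $F$. By
condition (b), $F$ is not contained in $D_i$. Thus $\cM|_F$ is a subsheaf
of $k(F)^N$ which equals $\cO_F^N$ outside $F\cap D_i$.

Filter $\cM|_F$ by the coordinate flag. The successive quotients have the
form $\cI_n\otimes\cO_F(C_n)$, where $\cI_n$ is an ideal of finite colength
and $C_n$ is a divisor supported on $F\cap D_i$. The set $F\cap D_i$ is
either empty or a fiber of a nonconstant morphism $F\to\bP^1$. So
$C_n^2\le0$, by Zariski's lemma. Therefore
$$\int_F\ch_2(\cM|_F)=\sum_{n=1}^N
\left(\tfrac12C_n^2-\length(\cO_F/\cI_n)\right)\le0.$$
Multiply by $e_F$ and sum over $F$.
\end{proof}

\subsection{Extension of transition matrices}
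Here we prove Theorem~\ref{t.hartogs}. For $a\neq b$, the inverse image of
$U_{a-b}$ in $Y$ is the complement of $E$ and of those $D_i$ for which
$\chi_i(a)\ne\chi_i(b)$. Consider the lattices $h_a\cO_{Y,P}^N$ along a
prime divisor $P$. If $P$ lies in none of $D_0,\dots,D_4$, this lattice is
independent of $a$. If $P$ is a component of $D_i$ with $i\ge1$, then by
condition (b) it depends only on $\chi_i(a)$.

We may therefore choose lattices along the five divisors independently.
For
$$t=(t_0;t_1,t_2,t_3,t_4)\in A\times\F_3^4,$$
let $\cM(t)\subset K^N$ be the reflexive sheaf whose lattice along $P$ is
$h_a\cO_{Y,P}^N$, where
\begin{itemize}
\item $a=t_0$, if $P$ is a component of $E$;
\item $a$ is any element with $\chi_i(a)=t_i$, if $P$ is a component of
$D_i$ with $i\ge1$;
\item $a$ is arbitrary, otherwise.
\end{itemize}
Put $\varphi(t)=c(\cM(t))$.

\begin{lemma} \label{l.pairs}
There are functions $\psi_{ij}$ of two variables such that
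$$\varphi(t)=\sum_{0\le i<j\le4}\psi_{ij}(t_i,t_j).$$
\end{lemma}

\begin{proof}
Choose a reflexive sheaf $\cN$ which is contained in all the $\cM(t)$ and
agrees with them outside $D_0\cup\dots\cup D_4$. For $0\le i\le4$, let
$\cM_i$ be the reflexive sheaf which has the lattices of $\cM(t)$ along the
components of $D_i$, and those of $\cN$ along all other prime divisors. It
depends only on $t_i$. The natural map
$$\sigma\colon\bigoplus_{i=0}^4\cM_i/\cN\longrightarrow\cM(t)/\cN$$
is an isomorphism at every point which lies on at most one of the $D_i$.
By additivity,
$$\varphi(t)=c(\cN)+\sum_{i=0}^4c(\cM_i/\cN)
+c(\operatorname{coker}\sigma)-c(\ker\sigma).$$
By condition (b), the intersections $D_i\cap D_j$ contain only finitely
many curves $\Gamma$, and the generic point of each lies on no third
divisor $D_l$. At that point $\sigma$ depends only on $t_i$ and $t_j$. The
lemma now follows from \eqref{eq.curves}, once we absorb the constant and
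the functions of one variable into the $\psi_{ij}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.hartogs}]
For $a,b\in A$ write $a_i=\chi_i(a)$ and $b_i=\chi_i(b)$. Set
$$\Phi(a,b)=\varphi(a;b_1,b_2,b_3,b_4).$$
For $1\le i\le4$, let $\Phi_i(a,b)$ be the value of $\varphi$ at the point
obtained from $(a;a_1,a_2,a_3,a_4)$ by replacing $a_i$ with $b_i$.

The sheaf $\cM(a;a_1,\dots,a_4)=h_a\cO_Y^N$ is free, so $\Phi(a,a)=0$. The
sheaf $h_b^{-1}\cM(a;b_1,\dots,b_4)$ equals $\cO_Y^N$ outside $E$, so
$\Phi(a,b)\ge0$ by Lemma~\ref{l.positive}. The sheaf which defines
$\Phi_i(a,b)$, multiplied by $h_a^{-1}$, equals $\cO_Y^N$ outside $D_i$, so
$\Phi_i(a,b)\le0$ by Lemma~\ref{l.negative}.

Now substitute the formula of Lemma~\ref{l.pairs} into the left side of the
following identity. The terms $\psi_{0j}$ cancel, and what remains is
\begin{multline*}
\Phi(a,b)-\sum_{i=1}^4\Phi_i(a,b)+3\Phi(a,a)\\
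=\sum_{1\le i<j\le4}\bigl(\psi_{ij}(b_i,b_j)-\psi_{ij}(b_i,a_j)
-\psi_{ij}(a_i,b_j)+\psi_{ij}(a_i,a_j)\bigr).
\end{multline*}
Sum over all $(a,b)\in A^2$. Since $\chi_i$ and $\chi_j$ are coordinates on
$A$, the quadruple $(a_i,a_j,b_i,b_j)$ runs exactly once through $\F_3^4$.
So the right side sums to zero, and
$$0\le\sum_{a,b}\Phi(a,b)=\sum_{a,b}\sum_{i=1}^4\Phi_i(a,b)\le0.$$
It follows that $\Phi(a,b)=0$ for all $a$ and $b$. By the equality case of
Lemma~\ref{l.positive}, we have
$h_b^{-1}h_a\cO_{Y,F}^N=\cO_{Y,F}^N$ for every essential $F$.
\end{proof}

\subsection{Schemes without the resolution property}
Theorem~\ref{t.node} is the case $V=Q$, $Y=\tQ$ of the next statement.

\begin{prop} \label{p.rank}
Let $V\to Q$ be a morphism of varieties and $z\in V$ a closed point over
the vertex. Suppose there is a test threefold $Y$ with an essential
component, and a morphism $Y\to V$ over $Q$ which maps $E$ to $z$. Let
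$z_a$, for $a\in A$, be the nine points of $X_V=X\times_QV$ over $z$. Then
a homomorphism of vector bundles on $X_V$ has the same rank at all the
$z_a$. The ideal sheaf of $z_a$ is not a quotient of a vector bundle.
\end{prop}

\begin{proof}
Let $u\colon\cV\to\cV'$ be a homomorphism of vector bundles on $X_V$.
Replacing $V$ by a neighborhood of $z$, and $Y$ by its inverse image, we
may choose frames for $\cV$ and $\cV'$ on each of the nine copies of $V$.
The nine resulting morphisms $Y\to X_V$ agree at the generic point of $Y$.
There $u$ becomes a linear map $u_K\colon K^N\to K^{N'}$, and the frames
become matrices $h_a\in\GL_N(K)$ and $h'_a\in\GL_{N'}(K)$. Both families
satisfy the hypothesis of Theorem~\ref{t.hartogs}.

Let $F$ be essential. The homomorphism $\cO_{V,z}\to\cO_{Y,F}$ is local.
Hence the rank of $u$ at $z_a$ is the rank of
$$u_K\colon h_a\cO_{Y,F}^N\to h'_a\cO_{Y,F}^{N'}$$
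modulo the maximal ideal. By Theorem~\ref{t.hartogs}, neither lattice
depends on $a$.

A surjection from a vector bundle onto the ideal sheaf of $z_a$ would give
a homomorphism to $\cO_{X_V}$ of rank $0$ at $z_a$ and of rank $1$ at $z_b$
for $b\ne a$.
\end{proof}

The group $\GL_2\times\GL_2$ acts on $Q$ by row and column operations, and
the action lifts to $\tQ$.

\begin{lemma} \label{l.general}
Suppose $k$ has characteristic zero. Let $\phi\colon V\to Q$ be a morphism
from an affine variety of dimension three such that $\phi^{-1}(0)$ is a
single point $z$. After composing $\phi$ with a general element of
$\GL_2\times\GL_2$, the hypothesis of Proposition~\ref{p.rank} holds.
\end{lemma}

\begin{proof}
The map $\phi$ has a finite nonempty fiber, so it is dominant. Choose a
projective resolution $Y\to V$ on which the functions $x_{ij}$ generate the
ideal of a divisor $E$ with simple normal crossings support. Then $Y$ maps
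to $\tQ$, and $E$ is the pullback of the exceptional divisor. Its support
is the fiber over $z$, so condition (a) holds.

Suppose no component of $E$ is essential. The image of $E$ in
$\bP^1\times\bP^1$ then has dimension at most one, so there are two
sections of $\cO(1,1)$ with no common zero on it. Regard them as linear
forms in the $x_{ij}$. Their common zero locus in $Y$ is the union of $E$
and a closed set disjoint from $E$. So $z$ is an isolated common zero of
two functions on the threefold $V$, contrary to Krull's theorem.

Finally, a general fiber of either projection $Y\to\bP^1$ contains no
component of $E$. A general fiber of $Y\to\bP^1\times\bP^1$ has dimension
one and meets $E$ in a finite set. Since
$D_1\cap D_3=D_2\cap D_4=\emptyset$, condition (b) holds after a general
translation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.klt}]
The implication (i) $\Rightarrow$ (ii) was recalled in
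Section~\ref{s.schemes}. To prove (ii) $\Rightarrow$ (iii), suppose a Weil
divisor $D$ is not $\Q$-Cartier at a point $\eta$ of codimension at most
three. We may assume that $Z$ is affine.

As $Z$ is log terminal, the algebras $\bigoplus_{m\ge0}\cO_Z(mD)$ and
$\bigoplus_{m\ge0}\cO_Z(-mD)$ are finitely generated. This is a consequence
of \cite{BCHM}; see \cite[Theorem~92]{Ko}. By \cite[Lemma~6.2]{KM}, there
are projective birational morphisms $Z^\pm\to Z$ from normal varieties,
with exceptional loci of codimension at least two, such that the strict
transform of $\pm D$ is $\Q$-Cartier and ample on $Z^\pm$. By the condition
on the codimension, these morphisms are isomorphisms over points of
codimension at most two, and their fibers over points of codimension three
have dimension at most one. In particular, $\eta$ has codimension exactly
three.

Choose $m>0$ such that $\pm mD$ is Cartier and generated by its global
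sections on $Z^\pm$. Since $k$ is infinite, there are sections
$$s_1,s_3\in\Gamma(Z,\cO_Z(mD)),\qquad s_2,s_4\in\Gamma(Z,\cO_Z(-mD))$$
such that the first pair has no common zero on the fiber of $Z^+$ over
$\eta$, and the second has none on the fiber of $Z^-$. The products
$x_{ij}=s_is_j$, for $i$ odd and $j$ even, are regular functions and define
a morphism $\phi\colon Z\to Q$. None of them is a unit at $\eta$, since
otherwise $mD$ would be principal there. Let $\xi$ be any other point of
$\Spec\cO_{Z,\eta}$. The morphisms $Z^\pm\to Z$ are isomorphisms over
$\xi$, and by properness neither pair of sections has a common zero over
$\xi$. So some $x_{ij}$ is a unit at $\xi$. Thus the closure of $\eta$ is
an irreducible component of $\phi^{-1}(0)$.

Let $z$ be a closed point of this component which lies on no other. Choose
$\dim Z-3$ functions on $Z$ whose common zero locus meets $\phi^{-1}(0)$ in
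a set having $z$ as an isolated point. Let $V$ be an irreducible component
through $z$ of that zero locus. Then $\dim V\ge3$, and $\phi|_V$ is
quasi-finite at $z$, so $\dim V=3$. Replace $V$ by an affine neighborhood
of $z$ containing no other point of $\phi^{-1}(0)$. By
Lemma~\ref{l.general} and Proposition~\ref{p.rank}, after translating
$\phi$, the scheme $X\times_QV$ does not have the resolution property. It
is locally closed in $X\times_QZ$, which therefore does not have the
resolution property either. But $X\times_QZ$ has affine diagonal and is
covered by nine copies of $Z$. So (ii) fails.

In dimension three, (iii) is the same as (i). Suppose $Z$ is a local
complete intersection satisfying (iii), and let $D$ be a Weil divisor. Some
multiple $mD$ is Cartier outside a closed subset of codimension at least
four. If $mD$ is not Cartier, localize at a generic point of its
non-Cartier locus. We obtain a nontrivial line bundle on the punctured
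spectrum of a complete intersection local ring of dimension at least four.
This contradicts Grothendieck's parafactoriality theorem
\cite[XI, 3.13]{SGA2}.
\end{proof}

\subsection{A class which is not represented by an Azumaya algebra}
Here we prove Theorem~\ref{t.brauer}. On $Q\smallsetminus\{0\}$, the planes
$P_1$ and $P_3$ are the zero loci of sections of $\cL$, while $P_2$ and
$P_4$ are the zero loci of sections of $\cL^{-1}$. So for each $i$ there is
a rational section $\ell_i$ of $\cL$ which generates it outside $P_i$.
Suppose that $n(a)$ depends only on $\chi_i(a)$. If $n(a)\ne n(b)$, then
$U_{a-b}$ does not meet $P_i$. Hence the sections $\ell_i^{n(b)-n(a)}$
define isomorphisms \eqref{eq.twisted} with $\cV_a=\cO_Q$, and
$\alpha_n=0$. In particular this holds when $n$ is constant. The sum of the
characteristic functions of the four lines $\ker\chi_i$ is $1+3\delta$.
Therefore $3\alpha_\delta=0$.

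It remains to show that there is no $\alpha_\delta$-twisted vector bundle
of positive rank; this also shows that $\alpha_\delta\ne0$. We prove that
if $(\cV_a)$ is an $\alpha_n$-twisted vector bundle of rank $N>0$, then
\begin{equation} \label{eq.sum}
\sum_{a\in A}n(a)\equiv0\pmod3.
\end{equation}

Choose a neighborhood of the vertex on which all the $\cV_a$ are free, and
let $Y\subset\tQ$ be its inverse image. Write $\cO_Y(p,q)$ for the pullback
of $\cO(p,q)$. Let $\cM_a$ be the tensor product of $\cO_Y(n(a),0)$ with
the pullback of $\cV_a$. The isomorphisms \eqref{eq.twisted} identify the
generic fibers of the $\cM_a$ with one vector space $K^N$, in which
$\cM_a=\cM_b$ over $U_{a-b}$. The endomorphism sheaves of the $\cM_a$ are
free subsheaves of $\End(K^N)$. By Theorem~\ref{t.hartogs}, they all have
the same stalk at the generic point of $E$.

Two lattices over a discrete valuation ring with the same endomorphism ring
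are homothetic. So, after twisting each $\cM_a$ by a multiple of $E$, we
may assume that the $\cM_a$ themselves agree at the generic point of $E$.
Since $\cO_Y(E)\simeq\cO_Y(-1,-1)$, we now have
$$\cM_a\simeq\cO_Y(p(a),q(a))^N,\qquad p(a)-q(a)=n(a),$$
with $p(a),q(a)\in\Z$. The lattice of $\cM_a$ along $D_i$ depends only on
$\chi_i(a)$, for $1\le i\le 4$, and its lattice along any other prime
divisor is independent of $a$. Hence
$$\det\cM_a=\det\cM_0\otimes
\cO_Y\Bigl(\sum_{i=1}^4\beta_i(\chi_i(a))\,D_i\Bigr)$$
for some functions $\beta_i\colon\F_3\to\Z$. Restricting to
$E=\bP^1\times\bP^1$ gives
$$N\bigl(p(a)-p(0)\bigr)=\beta_1(\chi_1(a))+\beta_3(\chi_3(a)).$$
In the coordinates $(\chi_1,\chi_3)$ on $A$, this implies
$p(s,t)=p(s,0)+p(0,t)-p(0,0)$. Summing over $(s,t)\in\F_3^2$, we find that
$\sum_ap(a)$ is divisible by $3$. The same argument with $\chi_2$ and
$\chi_4$ shows that $\sum_aq(a)$ is divisible by $3$. This proves
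\eqref{eq.sum}, which fails for $n=\delta$. \qed

\subsection{Representations of $G$}
Finally we prove Theorem~\ref{t.group}. Let $\rho$ be a representation of
$G\times_ST$. This group scheme is flat over the variety $T$, so it is
enough to show that $\rho$ is trivial at the generic point. We may
therefore assume that $T$ is affine, that it has exactly one point over the
vertex, and that $\rho$ takes values in $\GL_N$.

Let $Z=T\times_SQ$. It is \'etale over $Q$ and finite over $T$, and it has
a single point $z$ over the vertex. Every connected component of $Z$ maps
onto $T$ and so contains $z$. Hence $Z$ is a variety. Let $Y$ be the
blow-up of $Z$ at $z$, and $K$ its function field. Then $Y$ is a test
threefold with $E=\bP^1\times\bP^1$. The involution $\iota$ of $Z$ over
$T$, induced by $q\mapsto-q$, lifts to $Y$ and restricts to the identity on
$E$.

Over $Z\smallsetminus\{z\}$, the pullback of $G$ is the pullback of $H$. So
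$\rho$ gives a homomorphism $A\to\GL_N(K)$, $a\mapsto h_a$, such that $h_a$
is regular over $U_a$. By the construction of $G$,
$$\iota^*h_a=h_{-a}=h_a^{-1}.$$
Since $h_a^{-1}h_b=h_{b-a}$, Theorem~\ref{t.hartogs} applies and shows that
$h_a\in\GL_N(\cO_{Y,E})$. Let $\bar h_a\in\GL_N(k(E))$ be the reduction. As
$\iota$ acts trivially on $k(E)$, we have $\bar h_a^2=1$. Also
$\bar h_a^3=1$, so $\bar h_a=1$. It follows that $1+h_a+h_a^2$ reduces to
the scalar $3$ and is invertible. From
$(1-h_a)(1+h_a+h_a^2)=1-h_a^3=0$ we conclude that $h_a=1$. \qed

\end{document}
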